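\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\def\R{\mathbb R}\def\C{\mathbb C}\def\N{\mathbb N}\def\HH{\mathbb H}
\def\E{\mathcal E}\def\D{\mathcal D}\def\db{\bar\partial}
\def\lg{\langle}\def\rg{\rangle}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\ind{\operatorname{ind}}\def\rk{\operatorname{rank}}
\def\vO{\mathsf v_\Omega}\def\vM{\mathsf v_M}\def\HS{\mathrm{HS}}

\title[Sharp Weyl law for the $\bar\partial$-Neumann Laplacian]{Sharp Weyl law for the $\bar\partial$-Neumann Laplacian and two-term asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article concerns the eigenvalue counting function of the $\db$-Neumann Laplacian on a smooth bounded strongly pseudoconvex domain of $\C^n$. Its leading term, of order $\lambda^{2n}$ at frequency $\lambda$, was found by M\'etivier and contains a contribution of surface waves. We prove two results, in every form degree: (i) the remainder is $O(\lambda^{2n-1})$, and this is optimal; (ii) if the periodic billiard trajectories have measure zero, there is a second term, equal to that of the Dirichlet problem. These are the analogues of the theorems of Seeley and Ivrii for this non-elliptic boundary problem.

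No dynamical assumption is made on the surface waves. The reason is the slow propagation in the subelliptic regime, used by Arnaiz and Sun for damped Baouendi-Grushin waves, which we turn into a tool for counting eigenvalues.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
For the Dirichlet Laplacian on a smooth bounded domain of $\R^m$, Seeley \cite{Se} determined the number of eigenvalues below $\lambda^2$ up to $O(\lambda^{m-1})$. Ivrii \cite{Iv80} then established the second term conjectured by Weyl, provided that periodic billiard trajectories are rare. Both theorems extend to general elliptic boundary conditions \cite{Iv84}.

The $\db$-Neumann problem is the basic example outside this theory. The operator is the Laplacian, but the boundary condition is only subelliptic, and it carries so many surface waves that they modify the leading term. That term was computed by M\'etivier \cite{Met} in 1981. Beals and Stanton \cite{BS} later obtained a full expansion of the heat trace, but such an expansion does not yield a power saving for the counting function. To our knowledge, neither the sharp remainder nor the two-term law has been proved. We obtain both here.

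\subsection{Setup}
Let $\Omega\subset\C^n$, $n\geq2$, be a bounded strongly pseudoconvex domain with smooth boundary $M$. We use the Euclidean metric, and the $L^2$ norm of a $(0,q)$-form is that of its coefficients. The $\db$-Neumann Laplacian on $(0,q)$-forms is $\Box_q=\db\db^*+\db^*\db$, and $4\Box_q$ acts as $-\Delta$ on each coefficient. For $q\geq1$ it is positive with compact resolvent. For $q=0$ its kernel is the Bergman space and the rest of its spectrum is discrete (see \cite{Str}). We set
$$N_q(\lambda):=\#\{\text{eigenvalues of }4\Box_q\text{ in }(0,\lambda^2)\},\qquad
\vO:=\frac{\omega_{2n}|\Omega|}{(2\pi)^{2n}},\qquad \vM:=\frac{\omega_{2n-1}|M|}{(2\pi)^{2n-1}},$$
where $\omega_m$ is the volume of the unit ball of $\R^m$. M\'etivier's theorem reads
\begin{equation}\label{metivier}
N_q(\lambda)=\Big(\binom nq\vO+c_q\Big)\lambda^{2n}+o(\lambda^{2n}).
\end{equation}
For $1\leq q\leq n-1$, the constant $c_q>0$ is the integral over $M$ of an explicit function of the Levi eigenvalues. The operator $4\Box_n$ is the Dirichlet Laplacian, so $c_n=0$. The Hodge decomposition gives
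\begin{equation}\label{hodge}
\sum_{q=0}^n(-1)^qN_q(\lambda)=0,
\end{equation}
which determines $c_0$.

\begin{definition}
We say that $\Omega$ satisfies the non-periodicity condition (NP) if the points of $S^*\Omega$ lying on a periodic billiard trajectory form a set of measure zero.
\end{definition}

Condition (NP) holds for the ball, for strictly convex analytic domains \cite{SV}, and for generic domains \cite{PS}.

\subsection{Main results}
The first result requires no dynamical hypothesis.

\begin{thm}[Sharp remainder]\label{t:one}
For every $0\leq q\leq n$,
$$N_q(\lambda)=\Big(\binom nq\vO+c_q\Big)\lambda^{2n}+O(\lambda^{2n-1}).$$
\end{thm}

\begin{thm}[Two-term asymptotics]\label{t:two}
Assume that $\Omega$ satisfies (NP). Then for every $0\leq q\leq n$,
$$N_q(\lambda)=\Big(\binom nq\vO+c_q\Big)\lambda^{2n}-\frac14\binom nq\vM\,\lambda^{2n-1}+o(\lambda^{2n-1}).$$
In particular, the remainder in Theorem \ref{t:one} is optimal.
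\end{thm}

\begin{rem}
The Levi form enters the first term but not the second. The surface waves follow the sub-Riemannian geodesics of $M$, and we assume nothing about these curves, about the Reeb orbits, or about the multiplicities of the Levi eigenvalues. Condition (NP) is the one used in the Dirichlet case, and we do not remove it.
\end{rem}

\begin{rem}
On closed manifolds, remainder estimates for subelliptic operators are due to Melrose \cite{Mel} in the three-dimensional contact case and to Savale \cite{Sa} in the quasi-contact case. See also \cite[Sec. 3.2.5]{Iv16} for operators with symplectic degeneration and \cite{St} for compact Heisenberg manifolds. Leading terms for the Kohn Laplacian are found in \cite{Po,FKZ}. We do not use these results. Our boundary operator is a system, it depends nonlinearly on $\lambda$, and it degenerates on only one half of the characteristic cone.
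\end{rem}

\subsection{Structure of the article and strategy of proof}
Section \ref{s:prelim} separates the waves reflected at $M$ from the surface waves. The latter are counted through the Dirichlet-to-Neumann map, as in the work of Sj\"ostrand and Vodev \cite{SjV} on Rayleigh waves (see also \cite{HI}). Let $h=1/\lambda$, and let $\tau$ be the frequency transversal to the contact distribution of $M$. Following Arnaiz and Sun \cite{AS}, we distinguish two regimes.
\begin{itemize}
\item[(a)] Subelliptic regime: $h^{-1}\ll\tau\lesssim h^{-2}$. The main idea comes from \cite{AS}, which builds on \cite{BuS}. After averaging over the fast harmonic oscillations, a wave in this regime moves at speed $(h\tau)^{-1}$. This motion is detected by test operators renormalized by the transversal frequency. In Section \ref{s:sub} we use such an operator as a cutoff, namely a contact vector field divided by that frequency. Its commutator with the equation is $O(\tau^{-1})$, whereas an ordinary cutoff gives $O(h)$. This gain brings the errors below the second term. The spectrum is then compared with that of a model on the Heisenberg group, studied in Appendix \ref{a:model} by the commutator method of \cite{JMP}.
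\item[(b)] Compact regime: $|\tau|\lesssim h^{-1}$. The surface waves are counted by the usual semiclassical Weyl law. For the reflected waves, we show in Section \ref{s:compact} that the boundary condition can be replaced by a nearby elliptic one, to which Ivrii's theorem applies.
\end{itemize}
The results used as black boxes are stated in Appendix \ref{a:box}.

\section{Notations and Preliminaries}\label{s:prelim}

The case $q=n$ is covered by Lemma \ref{box:weyl}, and the case $q=0$ follows from the others by \eqref{hodge}. From now on $1\leq q\leq n-1$.

\subsection{Global Notations}
\begin{itemize}
\item We write $h=1/\lambda$ and $d=n-1$. For an operator, $\Re B=(B+B^*)/2$.
\item Let $\nu$ be the outer unit normal, $J$ the complex structure, $T=J\nu$ and $D_T=-iT$. The distribution $\D=T^\perp\subset TM$ is contact. For $\xi\in T^*M$ we have $|\xi|^2=|\xi_\D|^2+\xi_T^2$, where $\xi_\D=\xi|_\D$ and $\xi_T=\xi(T)$. We set $\Sigma^\pm=\{\xi_\D=0,\ \pm\xi_T>0\}$.
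\item $\E\to M$ is the bundle of $(0,q)$-forms with vanishing complex normal component. Its rank is $r=\binom{n-1}q$, and $\pi_\E$ is the orthogonal projection onto it. The operator $\Delta_\E\geq0$ is associated with the form $\|\nabla_Mf\|^2$ on sections of $\E$, and $\|f\|_s=\|(1+h^2\Delta_\E)^{s/2}f\|$.
\item $\Psi^m$ denotes the semiclassical pseudodifferential operators of order $m$ \cite{Zw}. An operator is \emph{negligible} if it is $O(h^\infty)$ between all Sobolev spaces. A symbol in $S^m$ is \emph{regular} if, for large $|\xi|$, it is homogeneous of degree $m$ modulo $S^{m-2}$. An element of $\Psi^m$ is regular if its local symbols are $a_0+ha_1$ modulo $h^2S^{m-2}$, with $a_j\in S^{m-j}$ regular and independent of $h$. Products and adjoints of regular operators are regular.
\item The index, $\ind$, of a Hermitian form or of a symmetric operator is the maximal dimension of a space of smooth sections on which it is negative definite.
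\item A small parameter $\delta>0$ is fixed before letting $h\to0$. Constants may depend on $\delta$, except in expressions such as $O(\delta)$, $C\delta$ and $C/\delta$, where the dependence is displayed.
\end{itemize}

\subsection{Reduction to the boundary}
Let $\mathcal C$ be the space of smooth forms on $\overline\Omega$ whose trace is a section of $\E$. It is a form core for $\Box_q$. Integration by parts gives $4\sum_j\|\partial_{\bar z_j}u\|^2=\|\nabla u\|^2-\lg D_Tu,u\rg_M$. By the Morrey-Kohn formula \cite[Ch. 2]{Str}, the quadratic form of $4\Box_q$ is therefore $Q_1$, where
$$Q_\kappa(u):=\|\nabla u\|^2-\kappa\lg D_Tu,u\rg_M+\lg Su,u\rg_M,\qquad 0<\kappa\leq1.$$
Here $S$ is a positive definite endomorphism of $\E$, given by the Levi form. In particular,
\begin{equation}\label{basic}
Q_\kappa(u)\geq(1-\kappa)\|\nabla u\|^2+c\|u\|_M^2.
\end{equation}
Let $N^\kappa(\lambda)$ be the index of $Q_\kappa-\lambda^2$ on $\mathcal C$, so that $N^1=N_q$.

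Fix a smooth function $\mu>0$ of $|\xi|^2$ such that
$$\mu^2\geq|\xi|^2-1,\qquad \mu^2=|\xi|^2-1\ \text{ for }|\xi|\geq1+\delta/2,\qquad \mu\geq2\ \text{ for }|\xi|\leq1.$$
Let $\mathcal P$ and $\Lambda$ be the Poisson and Dirichlet-to-Neumann parametrices of Lemma \ref{box:dtn}, acting on each coefficient. On sections of $\E$ we define
$$B_\kappa:=\pi_\E(\Re\Lambda-\kappa hD_T+hS)\pi_\E,\qquad B^\pm_\kappa:=B_\kappa\pm h^2(1+h^2\Delta_\E)^{-1/2}.$$
These are regular operators of order one, with principal symbol $\mu-\kappa\xi_T$.

Let $F^\flat$ and $F^\sharp$ consist of the smooth sections in the spectral subspaces of $h\Delta_\E^{1/2}$ for $[0,1-\delta]$ and $[1+\delta,\infty)$, respectively. Let $\mathcal V_\lambda$ be the space of $H^1$ forms with trace in $F^\flat$. We denote by $N^\kappa_\flat(\lambda;t)$ the number of eigenvalues of $Q_\kappa|_{\mathcal V_\lambda}$ below $(\lambda+t)^2$.

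\begin{lemma}\label{l:split}
For $\lambda$ large,
$$N^\kappa_\flat(\lambda;-h)+\ind B_\kappa^+-C\delta\lambda^{2n-1}\leq N^\kappa(\lambda)\leq N^\kappa_\flat(\lambda;h)+\ind B_\kappa^-+C\delta\lambda^{2n-1}.$$
Moreover, for every smooth section $f$,
\begin{equation}\label{Blower}
\lg B_1^\pm f,f\rg\geq ch\|f\|^2-C\|f\|_{-1/2}^2.
\end{equation}
\end{lemma}

\begin{proof}
By Weyl's law on $M$, the forms with trace in $F^\flat\oplus F^\sharp$ have codimension at most $C\delta\lambda^{2n-1}$ in $\mathcal C$. Each of them is uniquely written as $v+\mathcal Pf$, with $v\in\mathcal V_\lambda$ smooth and $f\in F^\sharp$. Set $\mathfrak q=h^2Q_\kappa-1$. For $u\in\mathcal C$, Green's formula gives
$$\mathfrak q(\mathcal Pf,u)=h\lg(\Lambda-\kappa hD_T+hS)f,u\rg_M+O(h^\infty)\|f\|_{-1/2}\big(\|u\|+\|u|_M\|_{-1/2}\big).$$
Since $F^\flat$ and $F^\sharp$ are microlocalized in disjoint sets, we get
\begin{equation}\label{decoupling}
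\mathfrak q(v+\mathcal Pf)=\mathfrak q(v)+h\lg B_\kappa f,f\rg+O(h^\infty)\big(\|v\|_{H^1}^2+\|f\|_{-1/2}^2\big).
\end{equation}
On $\mathcal V_\lambda$ we have $|\lg D_Tv,v\rg_M|\leq\lambda\|v\|_M^2$, so the trace inequality gives $\|v\|_{H^1}^2\leq 2Q_\kappa(v)+C\lambda^2\|v\|^2$. The error in $v$ is thus absorbed by replacing $\lambda$ with $\lambda\pm h$. The error in $f$ is at most $\frac12h^3\|f\|_{-1/2}^2$. This proves the upper bound.

For the lower bound, note that $\mu-\kappa\xi_T\geq1$ for $|\xi|\leq1$. Hence, for $f^\flat\in F^\flat$ and $f\in F^\sharp$,
$$\lg B^+_\kappa(f^\flat+f),f^\flat+f\rg\geq\lg B_\kappa f,f\rg+\tfrac12h^2\|f\|^2_{-1/2}.$$
The form on the right therefore has index at least $\ind B_\kappa^+-C\delta\lambda^{2n-1}$ on $F^\sharp$, and we conclude by \eqref{decoupling}.

For $f\in F^\sharp$, \eqref{Blower} follows from \eqref{basic}, \eqref{decoupling} and $\|\mathcal Pf\|^2\leq Ch\|f\|^2_{-1/2}$. In general, write $f=f_1+f_2$ with $f_1=\chi(h^2\Delta_\E)f$, where $\chi\in C_c^\infty(\R)$ equals one on $[0,4]$. Then $f_2\in F^\sharp$, and all terms containing $f_1$ are $O(\|f\|^2_{-1/2})$.
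\end{proof}

\section{Counting surface waves in the subelliptic regime}\label{s:sub}

The goal of this section is the following statement.

\begin{prop}\label{p:main}
There is a constant $c_*$, the same for both signs, such that
$$\ind B_1^\pm=c_*\lambda^{2n}-\Big(\frac r2\vM+O(\delta)+o(1)\Big)\lambda^{2n-1}.$$
\end{prop}

It already implies the first theorem.

\begin{proof}[Proof of Theorem \ref{t:one}]
The space $H_0^1$ has codimension $\dim F^\flat=O(\lambda^{2n-1})$ in $\mathcal V_\lambda$. By Lemma \ref{box:weyl}(a), $N^1_\flat(\lambda;\pm h)=\binom nq\vO\lambda^{2n}+O(\lambda^{2n-1})$. We conclude by Lemma \ref{l:split} and Proposition \ref{p:main}, with $\delta$ fixed. Comparison with \eqref{metivier} shows that $c_*=c_q$, for every $\delta$.
\end{proof}

\subsection{Reduction to a sub-Laplacian}
Let $\HH=\R^{2d}_w\times\R_s$ be the Heisenberg group, with dilations $\mathsf d_t(w,s)=(tw,t^2s)$ and left-invariant vector fields
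$$X_j=\partial_{w_j}-\tfrac12w_{j+d}\partial_s,\qquad X_{j+d}=\partial_{w_{j+d}}+\tfrac12w_j\partial_s,\qquad [X_j,X_{j+d}]=\partial_s\qquad(1\leq j\leq d).$$
Set $D=-i\partial_s$, $\xi_j=\xi(X_j)$ and $\zeta=\xi(\partial_s)$. We fix a finite cover of $M$ by relatively compact parts of Darboux charts, in which the $X_j$ span $\D$ and $\zeta>0$ on $\Sigma^+$. In each chart we identify sections of $\E$ isometrically with elements of $L^2(\HH;\C^r)$.

Choose a symbol $0\leq\chi_0\leq1$, homogeneous of degree zero for large $|\xi|$, and a large constant $R$, such that $\mu+\xi_T\geq c\lg\xi\rg$ on $\operatorname{supp}\chi_0$ and, in every chart,
\begin{equation}\label{R}
\chi_0=1\ \text{ on }\{\zeta\geq R/16\},\qquad \zeta\leq R/2\ \text{ on }\{|\xi|\leq2\}\cup\{|\xi_\D|\leq1,\ \xi_T\leq0\}.
\end{equation}
This is possible because the half-spaces $\{\zeta\geq0\}$ avoid a conic neighborhood of $\Sigma^-$. Let $G\in\Psi^{1/2}$ be regular and symmetric, with principal symbol $(\mu+\chi_0\xi_T)^{1/2}$. It is invertible for small $h$. We fix a sign and define
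$$H:=1+GB_1^\pm G.$$
Its principal symbol is $\mathsf h=1+(\mu+\chi_0\xi_T)(\mu-\xi_T)$. Increasing $R$ if necessary, we have $\mathsf h=|\xi_\D|^2$ on $\{\zeta\geq R/16\}$. By \eqref{Blower},
\begin{equation}\label{Hlower}
\lg Hu,u\rg\geq ch\|u\|_{1/2}^2-C\|u\|^2.
\end{equation}
The Friedrichs extension of $H$ thus has discrete spectrum. The projector $\Pi:=\mathbf 1_{H<1}$ satisfies
$$\rk\Pi=\ind B_1^\pm=O(h^{-4n}).$$

Given a constant $\sigma_1$, we consider frequencies $\tau$ in the range
\begin{equation}\label{range}
R/h\leq\tau\leq\sigma_1/h^2,\qquad\text{and we set}\quad\sigma=h^2\tau,\quad t=\tau^{-1/2}.
\end{equation}
Let $\|u\|_{(k)}$ be the sum of the $L^2(\HH)$ norms of all words of length at most $k$ in $hX_1,\dots,hX_{2d}$ and $D/\tau$, applied to $u$. All estimates below are uniform in the range \eqref{range}.

\begin{lemma}\label{l:local}
In each chart, write $|\xi_\D|^2=\sum g^{jk}\xi_j\xi_k$. There are smooth Hermitian matrices $a,b_j$, independent of $h$ and of the sign, such that the operator
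$$L:=\sum_{j,k}X_j^*g^{jk}X_k+\Re(aD)+\sum_j\Re(-ib_jX_j)$$
satisfies, for every cutoff $\gamma$ supported in the chart and every $\phi\in C_c^\infty((\frac18,8))$,
$$\|(H-h^2L)\,\gamma\,\phi(D/\tau)u\|\lesssim\tau^{-1}\|u\|_{(2)}.$$
\end{lemma}

\begin{proof}
Since $H$ is regular, the symbol of $H-h^2\sum X_j^*g^{jk}X_k$ on $\{\zeta\geq R/16\}$ equals $h\ell$ modulo $hS^{-1}+h^2S^0$, with $\ell$ Hermitian and homogeneous of degree one. By Taylor's formula near $\Sigma^+$, and division by $|\xi_\D|^2$ elsewhere,
$$\ell=a\zeta+\sum b_j\xi_j+\sum\ell_{jk}\xi_j\xi_k,$$
where the $\ell_{jk}$ are homogeneous of degree $-1$ and smooth away from $\Sigma^-$. Therefore
$$(H-h^2L)\gamma=\Big(h\sum_{|I|\leq2}E_I(hX)^I+h^2E'+E''\Big)\gamma,$$
where $E_I\in\Psi^{-1}$, $E'\in\Psi^0$, and $E''\in\Psi^2$ is microlocally negligible on $\{\zeta> R/16\}$.

The symbol of $\phi(D/\tau)$ is supported in $\{\zeta\geq R/8\}$ and has bounded derivatives, so $E''$ contributes $O(h^\infty)\|u\|_{(2)}$. For any cutoff $\gamma'$, the operator $E_I\gamma'hD$ is bounded, whence $\|E_I\gamma'\phi(D/\tau)\|\lesssim(h\tau)^{-1}$. As the $X_j$ commute with $D$ and $h^2\lesssim\tau^{-1}$, the lemma follows.
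\end{proof}

\subsection{The model operator}
For $p\in\HH$, define the unitary rescaling
$$\mathcal U_pu(w,s)=(h^{2d}/\tau)^{1/2}\,u\big(p\cdot(hw,s/\tau)\big).$$
It conjugates $D/\tau$ to $D$, and $hX_j$ to the field $X_j^\sigma$ obtained from $X_j$ by replacing $\partial_s$ with $\sigma\partial_s$. As $h\to0$ with $\sigma$ fixed, $\mathcal U_ph^2L\,\mathcal U_p^{-1}$ tends to
$$P^p=\sum(X_j^\sigma)^*g^{jk}(p)X_k^\sigma+\sigma a(p)D.$$
At a frequency $D=y>0$, this is a Landau Hamiltonian on $\R^{2d}$. Its levels are $\sigma y\,e_i(p)$, and each has density of states $(\sigma y/2\pi)^d$. Here $e_i(p)$ runs over the numbers $\sum_j(2k_j+1)\varpi_j+\alpha$, where $k\in\N^d$, the $\varpi_j>0$ are the symplectic eigenvalues of $g(p)$, and $\alpha$ is an eigenvalue of $a(p)$.

We claim that $e_i(p)\geq c>0$. Take $v\in\mathcal S(\HH)$ with $D$-frequencies in $[1,2]$, and $\gamma=1$ near $p$. Apply \eqref{Hlower} to $u=\gamma\,\mathcal U_p^{-1}v$, and use $|\lg hDu,u\rg|\leq C\|u\|^2_{1/2}$ together with Lemma \ref{l:local}, which holds for any $\sigma_1$. Letting $h\to0$, we obtain $\lg P^pv,v\rg\geq(c\sigma-C)\|v\|^2$, with constants independent of $\sigma$. The claim follows as $\sigma\to\infty$.

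Consequently, the function
$$\rho_p(y):=(y/2\pi)^d\,\#\{i:\ y\,e_i(p)<1\},\qquad y>0,$$
is uniformly bounded and vanishes for $y\geq1/c$. Counting lattice points in a simplex gives
\begin{equation}\label{rho0}
\rho_p(0^+)=r(2\pi)^{-2d}\operatorname{vol}\Big\{(\xi_j)\in\R^{2d}:\sum g^{jk}(p)\xi_j\xi_k<1\Big\}.
\end{equation}
The claim also gives $P^p\geq c\sum(X_j^\sigma)^*X_j^\sigma-C_1\sigma D_-$, where $y_-=\max(-y,0)$.

We now fix $\sigma_1$ large, depending only on $H$ and the charts. Choose a smooth convex function $W$, vanishing exactly on $[0,8]$ and quadratic near $\pm\infty$. After multiplying it by a large constant, we have
$$W(y)+\tfrac12\geq C_1\sigma_1y_-+c(1+y^2).$$
Take any point of a chart and translate it to the origin. Let $U$ be the image under $\mathsf d_{r_0}$ of the open unit ball, with $r_0$ small. Let $L'$ be obtained from $L$ by replacing each coefficient $b\in\{g^{jk},a,b_j\}$ with
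\begin{equation}\label{freeze}
b(0)+\chi_1(\mathsf d_{1/r_0}x)\big(b(x)-b(0)\big),
\end{equation}
where $\chi_1\in C_c^\infty(\HH)$ equals one on the unit ball. Thus $L'=L$ on $U$. The model operator on $L^2(\HH;\C^r)$ is
$$H':=h^2L'+W(D/\tau).$$

Fix real functions $\theta\in C_c^\infty(U)$ and $\beta\in C_c^\infty((\frac12,2))$, and $\psi\in C_c^\infty((-3,3);[0,1])$ equal to one on $[-1,2]$. Let $\mathbf e$ run over an orthonormal basis of $\C^r$ and let $\boldsymbol\delta_p$ be the Dirac mass at $p$. We set
$$u_p=(h^{2d}/\tau)^{1/2}\psi(H')(\boldsymbol\delta_p\mathbf e),\qquad f_p=\theta\,\beta(D/\tau)u_p.$$
The next proposition is proved in Appendix \ref{a:model}.

\begin{prop}\label{p:model}
If $r_0$ and then $h$ are small, $H'\geq-\frac12$ is selfadjoint and $\|u\|_{(2k)}\asymp\|(H'+1)^ku\|$ for each $k\in\N$. Moreover:
\begin{itemize}
\item[(i)] $\|u_p\|_{(k)}\leq C_k$ for all $p$, and $\|f_p\|\leq C_kh^k(1+|p|)^{-k}$ for $p\notin U$.
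\item[(ii)] $\|(H'-1\pm i\eta)^{-1}f_p\|_{(4)}\lesssim\eta^{-1/2}$ for $p\in U$ and $\eta>0$.
\item[(iii)] For $p\in U$,
$$\sum_{\mathbf e}\|\mathbf 1_{H'<1}f_p\|^2=\frac{\theta(p)^2}{2\pi}\int\beta(y)^2\rho_p(\sigma y)\,dy+O(\tau^{-3/4}).$$
\end{itemize}
\end{prop}

\subsection{Slow propagation}
We now transfer (iii) from $H'$ to $H$. Take a real $\chi\in C_c^\infty(U)$ equal to one near $\operatorname{supp}\theta$, and consider the contact vector field
$$V=\chi\partial_s+Y,\qquad Y=\sum_{j=1}^d\big((X_{j+d}\chi)X_j-(X_j\chi)X_{j+d}\big).$$
The components along $\partial_s$ cancel in $[X_j,V]$. Hence $[X_j,V]$ is a combination of $X_1,\dots,X_{2d}$ with coefficients in $C_c^\infty(U)$. Take a real $\phi\in C_c^\infty((\frac18,8))$ with $\phi(y)=1/y$ on $[\frac14,4]$, and define
$$K:=\frac1{i\tau}V\phi(D/\tau).$$
At frequencies $D\in[\tau/4,4\tau]$, this is the cutoff $\chi$ plus the corrector $-iYD^{-1}$. The corrector removes the fast oscillating part of the commutator with $H$.

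\begin{lemma}\label{l:K}
We have
$$\|Ku\|\lesssim\|u\|_{(1)},\qquad\|(HK-KH')u\|\lesssim\tau^{-1}\|u\|_{(3)},$$
and $Kf_p-f_p$, $K^*f_p-f_p$ are $O_{L^2}(h^\infty)$. For the ordinary cutoff $K_0=\theta\beta(D/\tau)$,
\begin{equation}\label{K0}
\|(HK_0-K_0H')u\|\lesssim h\|u\|_{(2)}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\tau^{-1}V=i\chi D/\tau+(h\tau)^{-1}hY$ and $h\tau\geq1$, we have $\|\tau^{-1}Vu\|\lesssim\|u\|_{(1)}$. This gives the first bound. As $\phi W=0$,
$$HK-KH'=(H-h^2L)K+\frac1{i\tau}[h^2L',V]\phi(D/\tau)+\frac1{i\tau}V[h^2L',\phi(D/\tau)].$$
The first term is controlled by Lemma \ref{l:local}. For the other two, write $h^2L'=\sum_{|I|\leq2}c_I(hX)^I$, where the $c_I$ have bounded derivatives and are constant outside a compact set. By the property of $[X_j,V]$, the operator $[h^2L',V]$ has the same form. This controls the second term. The kernel of $[c_I,\phi(D/\tau)]$ in the variable $s$ is
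$$\big(c_I(w,s)-c_I(w,s')\big)\,\tau\check\phi\big(\tau(s-s')\big).$$
Since the $X_j$ commute with $D$, this commutator is $O(\tau^{-1})$ for each norm $\|\cdot\|_{(k)}$. This controls the third term. The proof of \eqref{K0} is the same, using $[h^2L',\theta]=O(h)$.

The calculus in the variable $s$ gives $\big(1-(D/\tau)\phi(D/\tau)\big)\theta\beta(D/\tau)=O(\tau^{-\infty})$. It also gives $\gamma\phi(D/\tau)\gamma'=O(\tau^{-\infty})$ for cutoffs with disjoint supports. As $\chi=1$ and $Y=0$ near $\operatorname{supp}\theta$, the assertions on $f_p$ follow from Proposition \ref{p:model}(i).
\end{proof}

\begin{lemma}\label{l:compare}
For $p\in U$, we have $\|\Pi f_p\|^2=\|\mathbf 1_{H'<1}f_p\|^2+O(\tau^{-1}\log\tau)$.
\end{lemma}

\begin{proof}
Write $f=f_p$ and $\epsilon=\tau^{-1}$, and set
$$\mathsf m(z)=\lg(H-z)^{-1}f,f\rg,\qquad\mathsf m'(z)=\lg(H'-z)^{-1}f,f\rg.$$
Let $z=1\pm i\eta$ with $\epsilon\leq\eta\leq\epsilon^{-1}$, and let $u=(H'-z)^{-1}f$. Then $Ku\in C_c^\infty(U)$ and
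$$(H-z)^{-1}f=Ku-(H-z)^{-1}v,\qquad v:=(HK-KH')u+(Kf-f).$$
By Lemma \ref{l:K} and Proposition \ref{p:model}(ii), $\|v\|\lesssim\epsilon\eta^{-1/2}$. It follows first that $\|(H-z)^{-1}f\|\lesssim\eta^{-1/2}$, and then that
$$\mathsf m(z)-\mathsf m'(z)=\lg u,K^*f-f\rg-\lg v,(H-\bar z)^{-1}f\rg=O(\epsilon/\eta).$$
For $\eta\geq\epsilon^{-1}$ we use $\|Hf\|+\|H'f\|\lesssim1$. Both $\mathsf m(1+i\eta)$ and $\mathsf m'(1+i\eta)$ then equal $i\|f\|^2/\eta+O(\eta^{-2})$. Finally, $\Im\mathsf m'(1+i\epsilon)\lesssim1$ by Proposition \ref{p:model}(ii). We conclude by Lemma \ref{box:tauber}.
\end{proof}

\subsection{Summation over the frequency scales}

\begin{proof}[Proof of Proposition \ref{p:main}]
Cover $M$ by finitely many sets $U$ as above, with a partition of unity $\sum\theta^2=1$. Then $\rk\Pi=\sum_\theta\|\Pi\theta\|_\HS^2$. Choose $\beta$, and a smooth $\beta_-$ equal to one on $(-\infty,\frac12]$ and to zero on $[1,\infty)$, such that $\beta_-(y)^2+\sum_{j\geq0}\beta(2^{-j}y)^2=1$. With $\tau_j=2^jR/h$, we have
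$$\|\Pi\theta\|_\HS^2=I_-+\sum_{h^2\tau_j\leq\sigma_1}I_j+I_+,$$
where
$$I_-=\|\Pi\theta\beta_-(hD/R)\|^2_\HS,\qquad I_j=\|\Pi\theta\beta(D/\tau_j)\|_\HS^2,\qquad 0\leq I_+\leq\|\Pi\theta\mathbf 1_{h^2D\geq\sigma_1/2}\|^2_\HS.$$
Below, $\varphi$ denotes a normalized eigenfunction of $H$ with eigenvalue $E<1$.

\medskip\noindent$\bullet$ {\bf Step 1: Very high frequencies.}
Let $\Theta=\chi_2(h^2\Delta_\E^{1/2})$, where $\chi_2$ vanishes below a large constant $C_2$ and equals one above $2C_2$. Then $\Theta$ is bounded in $\Psi^0$, it has a scalar principal symbol, and $1-\Theta$ is smoothing. By \eqref{Hlower},
$$\|\Theta\varphi\|^2\leq\lg(H-E)\Theta\varphi,\Theta\varphi\rg=\tfrac12\lg[\Theta,[H,\Theta]]\varphi,\varphi\rg=O(h^2).$$
Since $\sigma_1$ is large compared with $C_2$, we have $\mathbf 1_{h^2D\geq\sigma_1/2}\,\theta(1-\Theta)=O(h^\infty)$. Thus $I_+=O(h^2)\rk\Pi$.

\medskip\noindent$\bullet$ {\bf Step 2: The dyadic pieces.}
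Fix $\tau=\tau_j$ and set $\psi_1=(1-\psi^2)^{1/2}$. Then
$$I_j=\|\Pi K_0\psi(H')\|_\HS^2+\|\Pi K_0\psi_1(H')\|_\HS^2.$$
For $v\in\mathcal S$, the function $u=(H'-E)^{-1}\psi_1(H')v$ satisfies $\|u\|_{(2)}\lesssim\|v\|$. By \eqref{K0},
$$\lg K_0\psi_1(H')v,\varphi\rg=\lg(K_0H'-HK_0)u,\varphi\rg=O(h)\|v\|.$$
The second term of $I_j$ is therefore $O(h^2)\rk\Pi$. The first equals $h^{-2d}\tau\sum_{\mathbf e}\int_\HH\|\Pi f_p\|^2dp$. By Lemma \ref{l:compare} and Proposition \ref{p:model},
$$I_j=\frac{h^{-2n}}{2\pi}\iint\theta(p)^2\beta\Big(\frac y{h^2\tau_j}\Big)^2\rho_p(y)\,dy\,dp+O(h^{-2d}\tau_j^{1/4})+O(h^2)\rk\Pi.$$
The errors $O(h^{-2d}\tau_j^{1/4})$ add up to $O(h^{3/2-2n})$. Since $\sigma_1$ is large, the cutoffs $\beta^2$ add up to $1-\beta_-(y/(Rh))^2$ on the support of $\rho_p$. In the term containing $\beta_-$ we substitute $y=h\zeta$, and use \eqref{rho0} and dominated convergence. This yields
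\begin{equation}\label{sumj}
\sum_jI_j=c_\theta h^{-2n}-\frac r{(2\pi h)^{2n-1}}\int_{|\xi_\D|<1,\ \zeta>0}\theta^2\beta_-\Big(\frac\zeta R\Big)^2dx\,d\xi+o(h^{1-2n})+O(h^2|\log h|)\rk\Pi,
\end{equation}
where $c_\theta=(2\pi)^{-1}\iint\theta(p)^2\rho_p(y)\,dy\,dp$.

\medskip\noindent$\bullet$ {\bf Step 3: Low frequencies.}
For large $|\xi|$, the symbol $\mathsf h-E$ is elliptic in a conic neighborhood of $\{\zeta\leq0\}$. Hence
$$\beta_-(hD/R)\theta\varphi=\beta_-(hD/R)\theta A\varphi+O(h^\infty),$$
where $A$ is a compactly microlocalized cutoff to a large ball in $\xi$. For $\psi_2\in C_c^\infty(\R)$, the Helffer-Sj\"ostrand formula shows that $\psi_2(H)$ is pseudodifferential over compact subsets of $T^*M$, with principal symbol $\psi_2(\mathsf h)$. The set $\{\mathsf h=1\}=\{\mu=\xi_T\}$ has measure zero. Approximating $\Pi$ from above and below by such operators, we get
\begin{equation}\label{Iminus}
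I_-=\frac r{(2\pi h)^{2n-1}}\int_{\mu<\xi_T}\theta^2\beta_-\Big(\frac\zeta R\Big)^2dx\,d\xi+o(h^{1-2n}).
\end{equation}

\medskip\noindent$\bullet$ {\bf Step 4: Conclusion.}
By the choice of $\mu$,
$$\{\mu<\xi_T\}=\{|\xi_\D|<1,\ \xi_T>0\}\setminus\mathcal K,\qquad\{|\xi|\leq1,\ \xi_T>0\}\subset\mathcal K\subset\{|\xi|\leq1+\delta,\ \xi_T>0\},$$
where $\mathcal K\subset\{|\xi_\D|<1\}$. Inside $\{|\xi_\D|<1\}$, the map $\xi\mapsto-\xi$ exchanges the bounded sets $\{\zeta<0<\xi_T\}$ and $\{\xi_T<0<\zeta\}$. By \eqref{R}, $\beta_-(\zeta/R)=1$ on these two sets and on $\mathcal K$. The integral in \eqref{Iminus} minus the one in \eqref{sumj} is thus $-\int_{\mathcal K}\theta^2$. Summing over $\theta$, with $c_*=\sum c_\theta$, we find
$$\big(1+O(h^2|\log h|)\big)\rk\Pi=c_*h^{-2n}-\frac{r\operatorname{vol}\mathcal K}{(2\pi h)^{2n-1}}+o(h^{1-2n}).$$
Since $(2\pi)^{1-2n}\operatorname{vol}\mathcal K=\frac12\vM+O(\delta)$, Proposition \ref{p:main} is proved.
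\end{proof}

\section{Reflected waves in the compact regime}\label{s:compact}

In this section we assume (NP), we take $\kappa=1-\delta^2$, and we write
$$\mathcal W(\lambda):=\binom nq\Big(\vO\lambda^{2n}-\frac14\vM\lambda^{2n-1}\Big).$$

\subsection{The elliptic comparison problem}

\begin{lemma}\label{l:elliptic}
We have $N^\kappa(\lambda)-\ind B_\kappa^\pm=\mathcal W(\lambda)+\big(\frac r2\vM+O(\delta)+o(1)\big)\lambda^{2n-1}$.
\end{lemma}

\begin{proof}
By \eqref{basic}, $Q_\kappa$ is coercive in $H^1$. Lemma \ref{box:weyl}(b) thus gives a two-term law for $N^\kappa$, and its coefficients can be read from the heat trace.

At $(x,\xi)\in T^*M$, the frozen problem is $-\partial_y^2+|\xi|^2$ on $\R_+$. The boundary condition is Dirichlet on $\E_x^\perp$ and $u'(0)=-\kappa\xi_Tu(0)$ on $\E_x$. For each of the $r$ components in $\E_x$, the difference with the Dirichlet heat semigroup at time $t$ has trace
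$$\tfrac12\,e^{-t(|\xi|^2-\kappa^2\xi_T^2)}\big(1+\operatorname{erf}(\kappa\xi_T\sqrt t)\big).$$
The odd part disappears on integration in $\xi$. What remains is $(1-\kappa^2)^{-1/2}$ times the value at $\kappa=0$, as found in \cite{MO}. By Lemma \ref{box:weyl}(c),
$$N^\kappa(\lambda)=\mathcal W(\lambda)+\frac r2(1-\kappa^2)^{-1/2}\vM\lambda^{2n-1}+o(\lambda^{2n-1}).$$

The symbol $\mu-\kappa\xi_T$ is positive and elliptic for large $|\xi|$. Outside the shell $1\leq|\xi|\leq1+\delta$, it is negative exactly on the half-ellipsoid $\{|\xi_\D|^2+(1-\kappa^2)\xi_T^2<1,\ \xi_T>0\}$ with the unit half-ball removed. The semiclassical Weyl law gives
$$\ind B_\kappa^\pm=\Big(\frac r2\big((1-\kappa^2)^{-1/2}-1\big)\vM+O(\delta)+o(1)\Big)\lambda^{2n-1}.$$
It remains to subtract the two formulas.
\end{proof}

\subsection{Stability of the reflected waves}

\begin{lemma}\label{l:rellich}
There is $\varepsilon=C\delta$ such that, for $\lambda$ large,
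$$N^\kappa_\flat(\lambda;-\varepsilon)\leq N^1_\flat(\lambda;\pm h)\leq N^\kappa_\flat(\lambda;\varepsilon).$$
\end{lemma}

\begin{proof}
Let $\kappa'\in[\kappa,1]$, and let $u$ be a normalized eigenfunction of $Q_{\kappa'}|_{\mathcal V_\lambda}$ with eigenvalue $E\geq(1-\delta)\lambda^2$. It solves $-\Delta u=Eu$ and has a smooth trace, so it is smooth on $\overline\Omega$. Rellich's identity, for a vector field extending $\nu$, gives
$$\|\partial_\nu u\|_M^2+E\|u\|_M^2-\|\nabla_Mu\|_M^2\leq C\big(\|\nabla u\|^2+E\big)\leq CE+C\lambda\|u\|_M^2.$$
Since $u|_M\in F^\flat$, we have $\|\nabla_Mu\|_M^2\leq(1-\delta)E\|u\|_M^2$. Therefore $\|u\|_M^2\leq C/\delta$ for $\lambda$ large.

The ordered eigenvalues are continuous and piecewise analytic in $\kappa'$, with derivative $-\lg D_Tu,u\rg_M$ for a suitable normalized eigenfunction $u$. While they exceed $(1-\delta)\lambda^2$, this derivative is at most $C\lambda/\delta$ in absolute value. As $1-\kappa=\delta^2$, their square roots move by at most $C\delta$ in this region. The lemma follows.
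\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
Set $\lambda_\pm=\lambda\pm2\varepsilon$. The spaces $\mathcal V_\lambda$ increase with $\lambda$, so Lemma \ref{l:rellich} gives
$$N_\flat^\kappa(\lambda_-;1/\lambda_-)\leq N_\flat^1(\lambda;\pm h)\leq N^\kappa_\flat(\lambda_+;-1/\lambda_+).$$
We bound the left side from below and the right side from above by Lemmas \ref{l:split} and \ref{l:elliptic}, applied at $\lambda_\pm$. This shows that
$$N_\flat^1(\lambda;\pm h)=\mathcal W(\lambda)+\Big(\frac r2\vM+O(\delta)+o(1)\Big)\lambda^{2n-1}.$$
We insert this formula and Proposition \ref{p:main} into Lemma \ref{l:split} for $Q_1$. The two terms $\frac r2\vM$ cancel, and
$$N_q(\lambda)=\mathcal W(\lambda)+c_q\lambda^{2n}+\big(O(\delta)+o(1)\big)\lambda^{2n-1}.$$
Since $\delta$ is arbitrary, Theorem \ref{t:two} follows.
\end{proof}

\appendix

\section{Spectral analysis of the model operator}\label{a:model}

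We prove Proposition \ref{p:model}. In the notation \eqref{range} we have $h=\sqrt\sigma\,t$. For a function $b$, set $b_{[t]}(w,s)=b\big(p\cdot(\sqrt\sigma\,tw,t^2s)\big)$. Then $\mathcal U_pH'\mathcal U_p^{-1}$ equals
$$P_t=\sum(X_j^\sigma)^*g^{jk}_{[t]}X_k^\sigma+\sigma\Re(a_{[t]}D)+\sqrt\sigma\,t\sum\Re\big(-i(b_j)_{[t]}X_j^\sigma\big)+W(D),$$
with the coefficients \eqref{freeze}. Likewise, $\mathcal U_pf_p$ equals
$$F_t=\theta_{[t]}\,\beta(D)\psi(P_t)(\boldsymbol\delta_0\mathbf e).$$
We regard $\sigma\in(0,\sigma_1]$ and $t\in[-t_0,t_0]$ as independent parameters, with $t_0$ small. Let $\mathcal H^k$ be the Sobolev spaces of the frame $X_1^\sigma,\dots,X^\sigma_{2d},\partial_s$, defined by duality for $k<0$. Their norms correspond to $\|\cdot\|_{(k)}$ under $\mathcal U_p$.

\medskip\noindent$\bullet$ {\bf Step 1: Regularity.}
As a form on $\mathcal H^1$, $P_t$ differs from $P^0+W(D)$ by $O(r_0+|t|)$. By the choice of $W$, for $r_0$ and $t_0$ small and every $p\in\HH$,
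\begin{equation}\label{coercive}
\lg(P_t+\tfrac12)u,u\rg\geq c_1\|u\|^2_{\mathcal H^1},
\end{equation}
where $c_1$ does not depend on $r_0$. Hence $P_t+1:\mathcal H^1\to\mathcal H^{-1}$ is invertible. The frame spans a Lie algebra, so its flows preserve each $\mathcal H^k$, and its commutators with $P_t$ have order two. By difference quotients and duality, $P_t+1:\mathcal H^{k+2}\to\mathcal H^k$ is an isomorphism for every integer $k$, with uniform bounds. This proves the first assertion of the proposition.

Let $\lg x\rg=(1+|w|^4+s^2)^{1/4}$ and $\mathcal H^{k,l}=\lg x\rg^{-l}\mathcal H^k$. The derivatives of $\lg x\rg^l$ along the frame are $O(\lg x\rg^{l-1})$. Using the calculus in the variable $s$ for $W(D)$, we see that $[P_t,\lg x\rg^l]$ maps $\mathcal H^{k+2,l-1}$ to $\mathcal H^k$. With $R_z=(P_t-z)^{-1}$, we have
$$\lg x\rg^lR_z=R_z\lg x\rg^l+R_z[P_t,\lg x\rg^l]R_z,$$
as one checks first with the bounded weights $\lg x\rg^l(1+\epsilon\lg x\rg)^{-l}$. By induction on $l$, for even $k$ and bounded $z$,
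\begin{equation}\label{weighted}
\|R_z\|_{\mathcal H^{k,l}\to\mathcal H^{k+2,l}}\leq C_{k,l}\operatorname{dist}\big(z,[-\tfrac12,\infty)\big)^{-l-1}.
\end{equation}

Write $\psi(P_t)=R_{-1}^j\psi_{(j)}(P_t)$, where $\psi_{(j)}(E)=(1+E)^j\psi(E)$, and apply the Helffer-Sj\"ostrand formula. Since $\boldsymbol\delta_0\mathbf e\in\mathcal H^{-2n,l}$ for all $l$, we find that $\psi(P_t)(\boldsymbol\delta_0\mathbf e)$ is bounded in the Schwartz space $\mathcal S$, uniformly in $p,\sigma,t$. In the range \eqref{range} and for $p\notin U$, we have $\lg x\rg\gtrsim h^{-1/2}\lg p\rg$ on $\operatorname{supp}\theta_{[t]}$. This proves (i).

From now on $p\in U$. The coefficients of $\partial_t^jP_t$ and their derivatives along the frame are $O(\lg x\rg^{2j})$. We may therefore differentiate $R_z$ in $t$, using \eqref{weighted}. It follows that $t\mapsto F_t$ is bounded in $C^2([-t_0,t_0];\mathcal S)$. It also follows that there is an integer $N_0$ such that
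\begin{equation}\label{C2}
\big|\partial_t^2\lg\psi_2(P_t)F_t,F_t\rg\big|\leq C\|\psi_2\|_{C^{N_0}}\qquad\text{for all }\psi_2\in C_c^\infty((-3,3)).
\end{equation}

\medskip\noindent$\bullet$ {\bf Step 2: Smoothness of the spectral measure.}
Let $\mathsf E=w\cdot\partial_w+2s\partial_s$, and let $\mathcal A=\mathsf E+n$ be the skew-adjoint generator of dilations. Then
$$[X_j^\sigma,\mathcal A]=X_j^\sigma,\qquad[D,\mathcal A]=2D,\qquad[W(D),\mathcal A]=2DW'(D),\qquad[b_{[t]},\mathcal A]=-\mathsf Eb_{[t]}.$$
The field $\mathsf E$ commutes with the rescaling, so $\sup|\mathsf E^kb_{[t]}|\leq\sup|\mathsf E^k(b(p\,\cdot))|$. By \eqref{freeze}, this is $O(r_0)$ for $k\geq1$ and $p\in U$. Thus $y\mapsto e^{-y\mathcal A}P_te^{y\mathcal A}$ is smooth with values in $\mathcal L(\mathcal H^1,\mathcal H^{-1})$, and its derivatives $P^{(k)}$ at $y=0$ are symmetric and uniformly bounded. Convexity gives $yW'(y)\geq W(y)$. Hence, for $r_0$ and $t_0$ small,
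\begin{equation}\label{mourre}
\lg P^{(1)}u,u\rg\geq2\lg P_tu,u\rg-\tfrac12c_1\|u\|^2_{\mathcal H^1}.
\end{equation}

Fix $j\geq1$, and let $\frac12\leq\Re z\leq2$ and $0<\Im z\leq1$. Set
$$P(\vartheta)=\sum_{k\leq j+1}\frac{(-i\vartheta)^k}{k!}P^{(k)},\qquad F(\vartheta)=\sum_{k\leq j+1}\frac{(i\vartheta)^k}{k!}\mathcal A^kF_t.$$
By \eqref{coercive} and \eqref{mourre}, for $0<\vartheta\leq\vartheta_0$ with $\vartheta_0$ small,
$$-\Im\lg(P(\vartheta)-z)u,u\rg-\vartheta\Re\lg(P(\vartheta)-z)u,u\rg\geq\tfrac14c_1\vartheta\|u\|^2_{\mathcal H^1}.$$
So $R(\vartheta)=(P(\vartheta)-z)^{-1}:\mathcal H^{-1}\to\mathcal H^1$ exists and is $O(1/\vartheta)$. We have
$$P'(\vartheta)=-i[P(\vartheta),\mathcal A]+O(\vartheta^{j+1}),\qquad F'(\vartheta)=i\mathcal AF(\vartheta)+O(\vartheta^{j+1}).$$
Differentiating $e^{-y\mathcal A}R(\vartheta)e^{y\mathcal A}$ at $y=0$ shows that $R(\vartheta)[P(\vartheta),\mathcal A]R(\vartheta)=[\mathcal A,R(\vartheta)]$.

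Consider $\Phi(\vartheta)=\lg R(\vartheta)^jF(\vartheta),F(-\vartheta)\rg$. In $\Phi'$, the terms containing $\mathcal A$ cancel, because $\mathcal A$ is skew-adjoint. Each remaining term contains a factor $O(\vartheta^{j+1})$ and at most $j+1$ resolvents. Hence $\Phi'=O(1)$. Integrating from $0$ to $\vartheta_0$, we obtain
\begin{equation}\label{lap}
|\lg R_z^jF_t,F_t\rg|\leq C_j.
\end{equation}

For $j=1$ this gives $\|R_{1\pm i\eta}F_t\|^2\lesssim\eta^{-1}$ when $\eta\leq1$, and the same bound is trivial when $\eta\geq1$. Splitting the spectrum at $E=2$, we have
$$\|(P_t+1)^2R_{1\pm i\eta}F_t\|\leq9\|R_{1\pm i\eta}F_t\|+(1+\eta^2)^{-1/2}\|(P_t+1)^2F_t\|.$$
This proves (ii). By \eqref{lap} and the Stieltjes inversion formula, the function $n_t(E):=\|\mathbf 1_{P_t<E}F_t\|^2$ is bounded in $C^k([\frac34,\frac54])$ for every $k$, uniformly in $p,\sigma,t$.

\medskip\noindent$\bullet$ {\bf Step 3: Expansion.}
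Take $\chi_3\in C_c^\infty((-\frac14,\frac14))$ with integral one and with vanishing moments of orders $1,\dots,3N_0$. For $0<\epsilon<1$, set $n_t^\epsilon=\int\chi_3(y)n_t(1+\epsilon y)\,dy$. By Step 2,
$$n_t^\epsilon=n_t(1)+O(\epsilon^{3N_0}).$$
On the other hand, $n_t^\epsilon=\lg\psi_2(P_t)F_t,F_t\rg$ for some $\psi_2$ with $\|\psi_2\|_{C^{N_0}}\lesssim\epsilon^{-N_0}$. The reflection $w\mapsto-w$ sends $(P_t,F_t)$ to $(P_{-t},F_{-t})$, so $n_t^\epsilon$ is even in $t$. By \eqref{C2},
$$n_t^\epsilon=n_0^\epsilon+O(t^2\epsilon^{-N_0}).$$
Choosing $\epsilon=t^{1/(2N_0)}$, we get $n_t(1)=n_0(1)+O(t^{3/2})$, and $t^{3/2}=\tau^{-3/4}$.

Finally, $P_0=P^p+W(D)$ commutes with $D$, and $W=0$ on $\operatorname{supp}\beta$. Plancherel's formula in $s$ gives
$$\sum_{\mathbf e}n_0(1)=\frac{\theta(p)^2}{2\pi}\int\beta(y)^2\rho_p(\sigma y)\,dy.$$
This proves (iii). \qed

\section{Some black-box lemmas}\label{a:box}

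The first lemma is the standard parametrix in the elliptic region; see \cite{SjV,Vo}.

\begin{lemma}\label{box:dtn}
There are an extension operator $\mathcal P:C^\infty(M)\to C^\infty(\overline\Omega)$ and a regular $\Lambda\in\Psi^1$ with principal symbol $\mu$, with the following property. If $A\in\Psi^0$ is microsupported in $\{|\xi|\geq1+3\delta/4\}$, then $(h^2\Delta+1)\mathcal PA$ and $(h\partial_\nu\mathcal P-\Lambda)A$ are negligible, and $\|\mathcal PAf\|^2\leq Ch\|f\|^2_{-1/2}$.
\end{lemma}

The regularity of $\Lambda$ is read from its construction. Its symbol solves a Riccati equation, in which each step is a division by $2(|\xi|^2-1)^{1/2}$. For $|\xi|\geq1+\delta/2$, the coefficient of $h^j$ is thus a finite sum of terms $c(x)\xi^\alpha(|\xi|^2-1)^{(1-j-|\alpha|)/2}$. Each of these is regular of order $1-j$.

\begin{lemma}\label{box:weyl}
Consider $-\Delta$ on $\C^m$-valued functions in $\Omega$, with differential boundary conditions arising from a Hermitian form that is coercive in $H^1$. These conditions are in particular elliptic. Let $N(\lambda)$ be the number of eigenvalues below $\lambda^2$.
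\begin{itemize}
\item[(a)] \textup{(\cite{Se})} For the Dirichlet condition, $N(\lambda)=m\vO\lambda^{2n}+O(\lambda^{2n-1})$.
\item[(b)] \textup{(\cite{Iv80,Iv84})} Under (NP), $N(\lambda)=m\vO\lambda^{2n}+b\lambda^{2n-1}+o(\lambda^{2n-1})$ for some constant $b$. For the Dirichlet condition, $b=-m\vM/4$.
\item[(c)] \textup{(\cite{Gr})} Up to $o(t^{1/2-n})$, the heat trace minus the Dirichlet heat trace equals $(2\pi)^{1-2n}$ times the integral over $T^*M$ of the corresponding relative trace for the frozen principal problems on the half-line.
\end{itemize}
\end{lemma}

The last lemma is a form of Pleijel's Tauberian inequality \cite{Pl}. We include its short proof.

\begin{lemma}\label{box:tauber}
Let $\mathsf m,\mathsf m'$ be the Stieltjes transforms of two finite positive measures $\varrho,\varrho'$ on $\R$ with the same mass. Set $\mathsf r(\eta)=|\mathsf m-\mathsf m'|(1+i\eta)$. Then for every $\epsilon>0$,
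$$|(\varrho-\varrho')((-\infty,1))|\leq C\Big(\epsilon\Im\mathsf m'(1+i\epsilon)+\epsilon\,\mathsf r(\epsilon)+\int_\epsilon^\infty\mathsf r(\eta)\,d\eta\Big).$$
\end{lemma}

\begin{proof}
For real $x$,
$$\Big|\mathbf 1_{x<0}-\frac12+\frac1\pi\int_\epsilon^\infty\frac{x\,d\eta}{x^2+\eta^2}+\frac1\pi\,\frac{\epsilon x}{x^2+\epsilon^2}\Big|\leq\frac{C\epsilon^2}{x^2+\epsilon^2}.$$
Indeed, for $x\neq0$ the left side is $\pi^{-1}|\arctan v-v/(1+v^2)|$ with $v=\epsilon/x$. Take $x=E-1$, integrate against $d\varrho(E)$ and $d\varrho'(E)$, and subtract.
\end{proof}

\end{document}
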